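# An obstruction to nonnegative Ricci curvature on contractible four-manifolds with convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact manifold with nonnegative Ricci curvature and strictly convex boundary is restricted by its fundamental group and by the obstructions to positive scalar curvature. We show that in dimension four there are further restrictions. We construct infinitely many compact contractible 4-manifolds that carry positive scalar curvature with strictly convex boundary, but carry no metric with nonnegative Ricci curvature, or even nonnegative Bakry–Émery Ricci curvature, and strictly convex boundary. As a consequence, there are smooth involutions of the standard 4-sphere that preserve a metric of positive scalar curvature but no metric of positive Ricci curvature. The obstruction comes from capping off the boundary to obtain a definite orbifold and studying an abelian gauge theory on it.

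## 1 Introduction

A basic question in Riemannian geometry is how much more topology positive Ricci curvature sees than positive scalar curvature does. By Myers' theorem, it sees the fundamental group. Beyond this the two conditions have been very hard to separate, and we know of no closed simply connected manifold that admits the second but not the first.

The same question arises for a compact manifold $W$ with boundary, where the natural conditions are $\mathrm{Ric}\ge 0$ and strict convexity of $\partial W$. Such manifolds are the pieces in Perelman's gluing construction [Pe, Bu]; see also [Wa]. Here too the known restrictions are of two kinds.

- The boundary is connected, $\pi_1(\partial W)\to\pi_1(W)$ is onto, and $b_1(W)=0$ (see [La, FL]).
- $W$ must admit positive scalar curvature with convex boundary.

In dimension three, $W$ is a ball [MSY, FL]. Contractible manifolds pass the first test automatically, which makes them a natural place to look for something new. Sweeney [Sw] has studied which curvature conditions single out the disk among them, and showed that positive scalar curvature with mean convex boundary does not.

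In this paper we show that there is a third kind of restriction. It applies equally to the *weighted*, or Bakry–Émery, Ricci tensor
$$\mathrm{Ric}_\varphi=\mathrm{Ric}+\mathrm{Hess}\,\varphi$$
of a metric and a smooth function $\varphi$ (see [Lo, RT]).

**Theorem 1.1.** *There are infinitely many compact contractible smooth 4-manifolds $W$, with pairwise distinct hyperbolic boundaries, such that:*

1. *$W$ embeds in the round $S^4$ as a domain with strictly mean convex boundary;*
2. *$W$ has a metric of positive scalar curvature with strictly convex boundary;*
3. *$W$ has no metric $g$ and function $\varphi$ with $\mathrm{Ric}_\varphi\ge0$ and strictly convex boundary. In particular, $W$ has no metric with $\mathrm{Ric}\ge 0$ and strictly convex boundary, and none with $\mathrm{Ric}>0$ and convex boundary.*

As far as we know, these are the first simply connected manifolds with connected boundary for which the Ricci condition is obstructed while the scalar curvature condition is not. Doubling gives a statement about a closed manifold.

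**Corollary 1.2.** *There are infinitely many pairwise nonconjugate smooth involutions of the standard $S^4$ that preserve a metric of positive scalar curvature but no metric of positive Ricci curvature.*

We construct the manifolds and prove (1) and (2) in Section 3. Part (3) follows from an inequality proved in Section 5. To state it, let $\Sigma=\Sigma(a_1,\dots,a_n)$ be a Seifert homology sphere, oriented as the link of a singularity. There are unique integers $0<\beta_i<a_i$ and $\kappa(\Sigma)$ such that
$$\sum_{i=1}^n\frac{\beta_i}{a_i}=\kappa(\Sigma)+\frac1{a_1\cdots a_n}.\tag{1.1}$$

**Theorem 1.3.** *Let $W$ be a compact oriented 4-manifold with $\mathrm{Ric}_\varphi\ge0$ and strictly convex boundary. Let $W'$ be obtained from $W$ by attaching 2-handles and 3-handles, and suppose that $\partial W'$ is a disjoint union of Seifert homology spheres $\Sigma_1,\dots,\Sigma_r$, oriented as above. If $b^-(W')=0$, then*
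$$\sum_{i=1}^r\big(\kappa(\Sigma_i)-1\big)\le b^+(W')+1 .$$

**Example 1.4.** Since $\frac12+\frac45+\frac57=2+\frac1{70}$, we have $\kappa(\Sigma(2,5,7))=2$. This homology sphere bounds a contractible Mazur manifold $M$ [AK]. Attaching one 3-handle to the boundary sum $M\natural M$ gives a manifold $W'$ with $b_2=0$ and two boundary components, for which the inequality reads $2\le1$. Hence $M\natural M$ has no metric with $\mathrm{Ric}\ge0$ and strictly convex boundary.

To prove Theorem 1.3, we cap off $W'$ by orbifold disk bundles and obtain a closed definite orbifold. We do not extend the pointwise curvature condition over the cap. We extend a spectral version of it, defined in Section 2.1. In Section 4 we show that this weaker condition bounds the index $I(L)$ of the anti-self-duality operator twisted by a line bundle $L$.

**Theorem 1.5.** *Let $X$ be a closed oriented 4-orbifold with $b^-(X)=0$ that has a spectrally positive weighted metric. Then $b_1(X)=0$, and $I(L)\le0$ for every orbifold line bundle $L$ on $X$.*

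Several ingredients come from earlier work.

- The orbifold and its line bundle are those of Fintushel and Stern [FS], with the opposite orientation.
- Spectral positivity of the Ricci curvature was studied by Elworthy and Rosenberg [ER] and by Carron and Rose [CR]. Our estimate on the cap is a form of Witten's deformation [Wi].
- The equations of Section 4 are a four-dimensional case of the Seiberg–Witten equations with two spinors (compare [HW]). Drawing an index inequality from a Borsuk–Ulam theorem follows Furuta [Fu].

The closest topological precedent is Casson's observation that a contractible 4-manifold can require 1-handles (see [Ki, Problem 4.18]). In our argument, the curvature hypothesis plays the role that the absence of 1-handles plays in his.

We do not settle the question for closed manifolds without a group action. Nor do we decide whether any contractible 4-manifold other than the ball has $\mathrm{Ric}\ge0$ and strictly convex boundary; see Question 6.2.

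**Convention.** Manifolds and orbifolds are smooth, compact and oriented, and four-dimensional ones are connected unless described as a union of pieces. Singular points of 4-orbifolds are isolated. Sobolev embeddings, elliptic estimates and Hodge theory are used on orbifolds by working in uniformizing charts. An unadorned norm $\|\cdot\|$ is the $L^2$ norm.

## 2 Preliminaries

### 2.1 Weighted metrics

A *weighted metric* is a pair $(g,\varphi)$ consisting of a metric and a smooth function. We write $w=e^{-\varphi}$, and we let $\rho(x)$ denote the lowest eigenvalue of $\mathrm{Ric}_\varphi$ at $x$.

**Definition 2.1.** A weighted metric on a closed orbifold $X$ is *spectrally positive* if there is an $\varepsilon>0$ such that
$$\int_X w\,\big(|\nabla u|^2+\rho\,u^2\big)\ \ge\ \varepsilon\,\|u\|^2$$
for all real functions $u\in L^2_1(X)$.

Let $t$ be the signed distance to $\partial W$, negative inside $W$. The boundary is *convex* (respectively, *strictly convex*) if $\mathrm{Hess}\,t$ is nonnegative (respectively, positive) on $T\partial W$.

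**Note 2.2.** Suppose that $g$ has convex boundary and positive Ricci or scalar curvature. Let $h$ be a function with positive outward derivative along $\partial W$. For small $s>0$, the metric $e^{2sh}g$ satisfies the same curvature condition and has strictly convex boundary.

### 2.2 The twisted anti-self-duality operator

Let $X$ be a closed 4-orbifold with a weighted metric, and let $L$ be a Hermitian orbifold line bundle with a unitary connection $A$. Write $d_A^2=-if_A\wedge$, so that $f_A$ is a closed real 2-form. For $a\in\Omega^1(L)$, set
$$\delta_Aa=w^{-1}d_A^*(wa)=d_A^*a+a(\nabla\varphi),\qquad \mu(a)=i\,a\wedge\bar a .$$
In a local unitary frame, $a=\alpha+i\beta$ with $\alpha,\beta$ real, and $\mu(a)=2\alpha\wedge\beta$. Thus $\mu(a)$ is a real 2-form, and
$$\mu(a)\wedge\mu(a)=0.\tag{2.1}$$
Superscripts $\pm$ denote self-dual and anti-self-dual parts.

**Lemma 2.3.** *Let $a\in\Omega^1(L)$, and write $f=f_A$ and $\mu=\mu(a)$. Then*
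$$\int w\big(|d_A^+a|^2-|d_A^-a|^2\big)=\int w\,f\wedge\mu-\mathrm{Re}\int dw\wedge a\wedge\overline{d_Aa},\tag{2.2}$$
$$\int w\big(2|d_A^+a|^2+|\delta_Aa|^2\big)=\int w\big(|\nabla_Aa|^2+\mathrm{Ric}_\varphi(a,a)-2\langle f^-,\mu^-\rangle\big)-\mathrm{Re}\int dw\wedge a\wedge\overline{d_Aa}.\tag{2.3}$$

*Proof.* We have $\overline{d_A^2a}=if\wedge\bar a$, and therefore
$$d\big(w\,a\wedge\overline{d_Aa}\big)=dw\wedge a\wedge\overline{d_Aa}+w\,d_Aa\wedge\overline{d_Aa}-w\,f\wedge\mu .$$
Integrating gives (2.2).

The Weitzenböck formula on $L$-valued 1-forms is
$$\big((d_A^*d_A+d_Ad_A^*)a\big)_j=(\nabla_A^*\nabla_Aa)_j+\sum_k\big(\mathrm{Ric}_{jk}-if_{kj}\big)a_k ,$$
and $-i\sum_{j,k}f_{kj}a_k\bar a_j=-\langle f,\mu\rangle$. The weight adds the term
$$(d_A\iota_{\nabla\varphi}+\iota_{\nabla\varphi}d_A)a=\nabla_{A,\nabla\varphi}\,a+\mathrm{Hess}\,\varphi\,(a),$$
which does not involve $f$. Pairing with $wa$ and integrating, we get
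$$\int w\big(|d_Aa|^2+|\delta_Aa|^2\big)=\int w\big(|\nabla_Aa|^2+\mathrm{Ric}_\varphi(a,a)-\langle f,\mu\rangle\big).$$
Add (2.2) to this, and use $f\wedge\mu=(\langle f^+,\mu^+\rangle-\langle f^-,\mu^-\rangle)\,\mathrm{vol}$. The result is (2.3). ∎

The operator
$$D_A=\delta_A\oplus d_A^+:\ \Omega^1(L)\longrightarrow\Omega^0(L)\oplus\Omega^+(L)$$
is elliptic. Its complex index $I(L)$ does not depend on $A$, $g$ or $\varphi$. We use three standard facts about it.

**(I1)** For the trivial bundle $\underline{\mathbb C}$, Hodge theory gives $I(\underline{\mathbb C})=b_1(X)-1-b^+(X)$.

**(I2)** By Kawasaki's index theorem [Ka2], $I(L)$ is the integral of a local characteristic form plus local contributions from the singular points. Suppose that $L$ is trivialized outside the interiors of disjoint compact suborbifolds $D_i$. Then $I(L)-I(\underline{\mathbb C})$ is a sum of terms, the $i$th of which depends only on $D_i$ and on $L|_{D_i}$ with its trivialization near $\partial D_i$.

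**(I3)** If $X$ is a complex orbifold surface and $L$ is holomorphic, then
$$I(L)=-\chi(X,L)-\chi(X,L^{-1}),$$
where $\chi$ is the Euler characteristic of the sheaf of invariant holomorphic sections. Indeed, on $(0,1)$-forms the symbol of $D_A$ is that of the Dolbeault operator of $L$. On $(1,0)$-forms it is conjugate to that of the Dolbeault operator of $L^{-1}$. See [Ka1] for the orbifold Dolbeault index.

### 2.3 Seifert homology spheres

We follow [FSt]. Let $a_1,\dots,a_n\ge2$ be pairwise coprime, with $n\ge3$. Let $B$ be the orbifold Riemann sphere with points of orders $a_1,\dots,a_n$. It carries a holomorphic orbifold line bundle $N$ of degree $1/(a_1\cdots a_n)$, whose local invariants are the integers $\beta_i$ of (1.1). The sheaf of invariant sections of $N$ is $\mathcal O_{\mathbb P^1}(-\kappa)$, where $\kappa=\kappa(\Sigma)$. Hence
$$\chi(B,N)=1-\kappa,\qquad\chi(B,\mathcal O)=1.\tag{2.4}$$
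The link $\Sigma=\Sigma(a_1,\dots,a_n)$ is the boundary of the disk bundle of $N^{-1}$. So the disk bundle $D(N)$ has boundary $-\Sigma$. It is a 4-orbifold with $n$ isolated singular points, and its intersection form is positive definite of rank one.

### 2.4 Borsuk's theorem

**Lemma 2.4.** *Let $D:E\to F$ be a Fredholm operator of positive index between real Banach spaces. Let $\mathcal N:E\to F$ be continuous and odd, and suppose that it takes bounded sets to relatively compact sets. Then $D+\mathcal N$ has a zero on every sphere centered at the origin.*

*Proof.* Choose a finite rank operator $K$ such that $D+K$ is onto. Its kernel contains a vector $z\neq0$. Let $E'$ be a closed complement of this kernel, and let $G:F\to E'$ be the inverse of $(D+K)|_{E'}$. On $E'\oplus\mathbb Rz$, the map $G\circ(D+\mathcal N)$ is an odd compact perturbation of the identity. Its values lie in the proper closed subspace $E'$. By Borsuk's theorem for the Leray–Schauder degree [De, §8], such a map has a zero on every sphere centered at the origin. ∎

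## 3 Failure of the scalar curvature obstruction

We now construct the manifolds of Theorem 1.1. Let $M$ be the Mazur manifold of [AK] with boundary $\Sigma=\Sigma(2,5,7)$. It is contractible and has one handle of each index $0,1,2$. Put $W_0=M\natural M$ and $Y=\partial W_0=\Sigma\#\Sigma$.

**Proposition 3.1.** *There are homology cobordisms $U_1,U_2,\dots$ starting at $Y$, each consisting of one 1-handle and one 2-handle, such that the manifolds $W_j=W_0\cup U_j$ are contractible and have pairwise distinct hyperbolic boundaries. For every $j\ge0$:*

1. *the double of $W_j$ is diffeomorphic to $S^4$;*
2. *$W_j$ embeds in the round $S^4$ with strictly mean convex boundary;*
3. *the double of $W_j$ has a metric of positive scalar curvature invariant under its reflection;*
4. *$W_j$ has a metric of positive scalar curvature with strictly convex boundary.*

*Proof.* Attach a 1-handle to $W_0$, so that the boundary becomes $Y\#(S^1\times S^2)$. By a theorem of Myers [My], the circle $S^1\times\{\mathrm{pt}\}$ is homotopic to a knot with hyperbolic complement. Attach a 2-handle along this knot. Every framing gives a homology cobordism and a contractible manifold. By Thurston's hyperbolic Dehn surgery theorem [Th], all but finitely many framings give a hyperbolic boundary, and infinitely many volumes occur. Choose framings with distinct volumes.

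For (1) we use Mazur's argument [Ma]. In the boundary of a 5-manifold, homotopic circles are isotopic. So in $W_j\times[0,1]$ each 2-handle cancels the corresponding 1-handle. Hence $W_j\times[0,1]\cong B^5$, and its boundary, the double of $W_j$, is $S^4$.

Lawson and Michelsohn [LM] show that a domain built from handles of codimension at least two can be isotoped to have strictly mean convex boundary. All handles of $W_j\subset S^4$ have index at most two, so (2) follows.

A manifold with positive scalar curvature and strictly mean convex boundary has a reflection-invariant metric of positive scalar curvature on its double [GL, BH]. This gives (3). The boundary of $W_j$ is totally geodesic in that metric, so Note 2.2 gives (4). ∎

## 4 Gauge-theoretic obstructions to spectral positivity

In this section we prove Theorem 1.5. If $L$ has a connection with $f_A^-=0$, the curvature term in (2.3) vanishes. The last term of (2.3), which comes from the weight, is still uncontrolled. We control it by letting the connection depend on $a$, and considering the equations
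$$d_A^+a=0,\qquad\delta_Aa=0,\qquad f_A^-=-\mu(a)^-.\tag{4.1}$$

*Proof of Theorem 1.5.* Fix a spectrally positive weighted metric on $X$. Kato's inequality $|\nabla|a||\le|\nabla_Aa|$ and Definition 2.1 give
$$\int w\big(|\nabla_Aa|^2+\mathrm{Ric}_\varphi(a,a)\big)\ \ge\ \varepsilon\|a\|^2\tag{4.2}$$
for every unitary connection $A$ and every $a\in\Omega^1(L)$.

First take the product connection on the trivial bundle. Every class in $H^1(X;\mathbb C)$ is represented by a closed form $a$ with $\delta a=0$. By (2.3) and (4.2), this form vanishes. Thus $b_1(X)=0$.

Now let $L$ be arbitrary, and let $A_0$ be a connection whose curvature form $f_0$ is harmonic. Since $b^-(X)=0$, we have $f_0^-=0$. Fix $p>4$, and let
$$E=L^p_1(\Lambda^1\otimes L),\qquad F=L^p\big((\Lambda^0\oplus\Lambda^+)\otimes L\big).$$
Since $b_1(X)=b^-(X)=0$, each $a\in E$ determines a unique real 1-form $\eta(a)$ with
$$d^*\eta(a)=0,\qquad d^-\eta(a)=-\mu(a)^-,$$
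and $\|\eta(a)\|_{L^p_1}\le C\|\mu(a)\|_{L^p}$. Define the connection $A(a)$ by $d_{A(a)}=d_{A_0}-i\eta(a)$. Its curvature form is $f_0+d\eta(a)$, so it satisfies the third equation in (4.1).

Consider the map
$$\Psi:E\to F,\qquad\Psi(a)=D_{A(a)}\,a=D_{A_0}a+\mathcal N(a).$$
Here $\mathcal N(a)$ is a pointwise bilinear expression in $\eta(a)$ and $a$. Since $\eta(-a)=\eta(a)$, the map $\mathcal N$ is odd. It is continuous from $C^0$ to $L^p$, and the inclusion $E\subset C^0$ is compact. Hence $\mathcal N$ takes bounded sets to relatively compact sets.

Let $a$ be a zero of $\Psi$, and write $A=A(a)$, $f=f_A$ and $\mu=\mu(a)$. By elliptic bootstrapping, $(A,a)$ is a smooth solution of (4.1). In the claims below, constants depend only on $X$, $g$, $\varphi$, $L$, $A_0$ and $p$.

**Claim 1.** $2\|d_Aa\|^2\le\|f_0\|^2$.

The form $\Phi=f+\mu$ is self-dual by (4.1). Applying (2.2) with weight $1$ gives $\int f\wedge\mu=-\|d_Aa\|^2$. Since $f$ is cohomologous to the self-dual form $f_0$, we have $\int f\wedge f=\|f_0\|^2$. Using (2.1), we get
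$$0\le\|\Phi\|^2=\int\Phi\wedge\Phi=\int f\wedge f+2\int f\wedge\mu=\|f_0\|^2-2\|d_Aa\|^2 .$$

**Claim 2.** $\|a\|\le C$.

Substituting (4.1) into (2.3) gives
$$\int w\big(|\nabla_Aa|^2+\mathrm{Ric}_\varphi(a,a)+2|\mu^-|^2\big)=\mathrm{Re}\int dw\wedge a\wedge\overline{d_Aa}.$$
By (4.2), it follows that $\varepsilon\|a\|^2\le C\|a\|\,\|d_Aa\|$. Now apply Claim 1.

**Claim 3.** $\sup|a|\le C$.

The unweighted case of (2.3) is the integrated form of the operator identity
$$2d_A^*d_A^++d_Ad_A^*=\nabla_A^*\nabla_A+\mathrm{Ric}+\mathcal F_A .$$
Here $\mathcal F_A$ is the Hermitian bundle endomorphism with $\langle\mathcal F_Ab,b\rangle=-2\langle f^-,\mu(b)^-\rangle$. For our solution,
$$\langle\mathcal F_Aa,a\rangle=2|\mu^-|^2\ge0,\qquad d_A^+a=0,\qquad d_A^*a=-a(\nabla\varphi).$$
Consequently $\mathrm{Re}\langle\nabla_A^*\nabla_Aa,a\rangle\le C(|\nabla_Aa|+|a|)\,|a|$ at every point. Therefore
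$$\tfrac12\,d^*d\,|a|^2=\mathrm{Re}\langle\nabla_A^*\nabla_Aa,a\rangle-|\nabla_Aa|^2\le C'|a|^2 .$$
The mean value inequality for subsolutions gives $\sup|a|^2\le C''\|a\|^2$. Now apply Claim 2.

By Claim 3, $\mu(a)$ is bounded in $L^p$, so $\eta(a)$ is bounded in $C^0$. Hence $D_{A_0}a=-\mathcal N(a)$ is bounded in $L^p$, and the elliptic estimate for $D_{A_0}$ bounds $a$ in $E$. Thus the zero set of $\Psi$ is bounded.

If $I(L)$ were positive, Lemma 2.4 would give a zero of $\Psi$ on every sphere in $E$. So $I(L)\le0$. ∎

**Note 4.1.** The pair $(A,a)$ can be assembled into an $SU(1,1)$ connection. Equations (4.1) then say that its curvature is self-dual in the compact direction of the Lie algebra and anti-self-dual in the other two. The Killing form has opposite signs in these directions, which explains why the Chern–Weil integral bounds both $\|\Phi\|$ and $\|d_Aa\|$ in Claim 1.

## 5 Capping off a convex boundary

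To apply Theorem 1.5, we must close up $W$ without losing spectral positivity.

**Definition 5.1.** A *cap* for $W$ is a compact 4-orbifold $V$ with $\partial V=-\partial W$ that carries a Morse function with the following properties:

- $\partial V$ is a regular level set, on which the function takes its minimum;
- every critical point has index at least two;
- every singular point of $V$ is a nondegenerate local maximum.

By the equivariant Morse lemma, near each critical point the function has the form $c+\frac12\sum\pm x_i^2$ in a chart on which the local group acts orthogonally.

**Proposition 5.2.** *Suppose that $(g,\varphi_0)$ is a weighted metric on $W$ with $\mathrm{Ric}_{\varphi_0}\ge0$ and strictly convex boundary. If $V$ is a cap for $W$, then $X=W\cup V$ has a spectrally positive weighted metric.*

*Proof.* Extend $g$ smoothly a little past $\partial W$. Choose $\delta>0$ so small that, for $|t|\le\delta$, the signed distance $t$ is smooth and its level sets are strictly convex. Let $\beta$ be a smooth function with $\beta=0$ on $(-\infty,-\delta]$ and $\beta',\beta''>0$ on $(-\delta,\delta]$.

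Define $\psi$ to be $\beta(t)$ on $W\cup\{0\le t\le\delta\}$. The rest of $X$ is a copy of $V$, so we can extend $\psi$ over it as a Morse function as in Definition 5.1. Extend $g$ over $X$ so that it is Euclidean in disjoint Morse charts around the critical points of $\psi$ in $V$. Extend $\varphi_0$ so that it vanishes on these charts.

Let $\theta$ and $\rho_0$ be the lowest eigenvalues of $\mathrm{Hess}\,\psi$ and $\mathrm{Ric}_{\varphi_0}$. In the collar, $\mathrm{Hess}\,\psi=\beta''dt^2+\beta'\,\mathrm{Hess}\,t$. Hence
$$\theta\ge0\ \text{ on }W,\qquad\theta>0\ \text{ on }\{-\delta<t\le\delta\}.\tag{5.1}$$
We will show that $\varphi=\varphi_0+2T\psi$ is spectrally positive for large $T$. Note that $\rho\ge\rho_0+2T\theta$.

Define a vector field $Z$ as follows.

- On $W\cup\{0\le t\le\delta\}$, put $Z=\chi\nabla\psi$. Here $0\le\chi\le1$, with $\chi=1$ on $W$ and $\chi=0$ near $t=\delta$.
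- In each Morse chart, put $Z=\chi\sum x_i\partial_i$. Here $0\le\chi\le1$ is a radial cutoff function equal to $1$ near the origin.
- Elsewhere, put $Z=0$ and $\chi=0$.

Then $|Z|=\chi|\nabla\psi|$ everywhere.

Let $dm=e^{-\varphi_0}\mathrm{vol}$, and let $\mathrm{div}_0$ be the divergence with respect to $dm$. Given $u\in L^2_1(X)$, write $u=e^{T\psi}b$. Then $w|\nabla u|^2\,\mathrm{vol}=|\nabla b+Tb\nabla\psi|^2\,dm$, and
$$|\nabla b+Tb\nabla\psi|^2=|\nabla b+TbZ|^2+T^2(1-\chi^2)|\nabla\psi|^2b^2+T\langle\nabla\psi-Z,\nabla(b^2)\rangle .$$
Integrating the last term by parts gives
$$\int_Xw\big(|\nabla u|^2+\rho u^2\big)\ \ge\ \int_X\big(|\nabla b+TbZ|^2+P\,b^2\big)\,dm,\tag{5.2}$$
where
$$P=T^2(1-\chi^2)|\nabla\psi|^2+Tq+\rho_0,\qquad q=2\theta-\mathrm{div}_0(\nabla\psi-Z).$$

**Claim.** For large $T$, we have $P\ge1$ on $V$.

The coefficient of $T^2$ is nonnegative, and on $V$ it vanishes exactly on the compact set $\{\chi=1\}\cap V$. On this set $d\chi=0$, since $\chi$ attains its maximum there. We check that $q>0$ on this set.

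At its points in the collar, $\mathrm{div}_0\big((1-\chi)\nabla\psi\big)=0$, so $q=2\theta>0$ by (5.1). At its points in a Morse chart of index $\lambda\ge2$, we have
$$\theta=-1,\qquad\mathrm{div}_0\nabla\psi=4-2\lambda,\qquad\mathrm{div}_0Z=4,$$
so $q=2\lambda-2\ge2$.

Thus $q$ has a positive lower bound on a neighborhood of $\{\chi=1\}\cap V$ in $V$. Outside that neighborhood, the coefficient of $T^2$ has a positive lower bound. Since $q$ and $\rho_0$ are bounded and independent of $T$, the Claim follows.

Fix such a $T$. On $W$ we have $Z=\nabla\psi$ and $P=2T\theta+\rho_0\ge2T\theta$. So (5.2) gives
$$\int_Xw\big(|\nabla u|^2+\rho u^2\big)\ \ge\ \int_Ww\big(|\nabla u|^2+2T\theta\,u^2\big)+\int_Vw\,u^2 .$$
By (5.1), $\theta$ is nonnegative on $W$ and positive on a nonempty open subset of it. Since $W$ is connected, the Poincaré inequality bounds the first integral on the right below by a positive multiple of $\int_Wu^2$. This proves the proposition. ∎

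**Note 5.3.** At a critical point of index one we would have $q=0$, and the proof would fail.

We next show that Seifert disk bundles can be used in a cap, and we compute their contribution to the index. We keep the notation of Section 2.3. Let $C\subset D(N)$ be the zero section. The orbifold line bundle $\mathcal O(C)$ is trivialized away from $C$ by its canonical section.

**Lemma 5.4.** *The orbifold $D(N)$ has a Morse function with the three properties in Definition 5.1. The contribution of $(D(N),\mathcal O(C))$ to the difference in* (I2) *is $\kappa(\Sigma)$.*

*Proof.* Let $\pi:D(N)\to B$ be the projection, and let $|z|$ be the fiber norm. Choose a Morse function $k$ on $B$ for which every orbifold point is a nondegenerate local maximum. Let $\zeta$ be a cutoff function equal to $1$ near $0$ and to $0$ near $1$. For small $s>0$, consider
$$1-|z|^2+s\,\zeta(|z|^2)\,k\circ\pi .$$
Its radial derivative is negative away from $C$. Its critical points are therefore the critical points of $k$ on $C$, with their indices raised by two. The singular points have index four. This proves the first statement.

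For the second, embed $D(N)$ in the compact ruled orbifold surface $S=\mathbb P(N\oplus\mathcal O)$. The normal bundle of $C$ in $S$ is $N$, so there are exact sequences
$$0\to\mathcal O_S\to\mathcal O_S(C)\to N\to0,\qquad0\to\mathcal O_S(-C)\to\mathcal O_S\to\mathcal O_C\to0 .$$
They remain exact on taking invariants under the local groups. By (I3) and (2.4),
$$I(\mathcal O_S(C))-I(\mathcal O_S)=-\chi(B,N)+\chi(B,\mathcal O)=\kappa(\Sigma).$$
By (I2), this is the contribution of $D(N)$ in any closed orbifold containing it. ∎

*Proof of Theorem 1.3.* Let $D(N_i)$ be the disk bundle with boundary $-\Sigma_i$, and put
$$X=W'\cup D(N_1)\cup\dots\cup D(N_r).$$
The closure $V$ of $X\setminus W$ consists of 2-handles, 3-handles and these disk bundles. Concatenating the Morse function of the handles with those of Lemma 5.4 shows that $V$ is a cap for $W$. By Proposition 5.2, $X$ has a spectrally positive weighted metric.

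The $\Sigma_i$ are homology spheres, and each $D(N_i)$ is positive definite of rank one. Hence
$$b^-(X)=0,\qquad b^+(X)=b^+(W')+r .$$
In particular, Theorem 1.5 applies to $X$, and $b_1(X)=0$.

Let $L$ be the line bundle that is trivial on $W'$ and equal to $\mathcal O(C_i)$ on $D(N_i)$. By (I1), (I2) and Lemma 5.4,
$$I(L)=\sum_{i=1}^r\kappa(\Sigma_i)-1-b^+(W')-r .$$
Theorem 1.5 says that $I(L)\le0$, which is the desired inequality. ∎

## 6 Examples

In this section we prove Theorem 1.1 and Corollary 1.2, using the manifolds $W_j$ of Proposition 3.1.

*Proof of Theorem 1.1.* Fix $j\ge1$. Parts (1) and (2) are contained in Proposition 3.1.

For (3), glue a copy of $-U_j$ to $W_j$ along $\partial W_j$. Read from that end, $-U_j$ consists of one 2-handle and one 3-handle. The result is a homology ball with boundary $\Sigma\#\Sigma$, where $\Sigma=\Sigma(2,5,7)$. Attach one more 3-handle along the summing sphere. We obtain a manifold $W'$ with $b_2(W')=0$ and $\partial W'=\Sigma\sqcup\Sigma$.

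Suppose that $W_j$ had a weighted metric with $\mathrm{Ric}_\varphi\ge0$ and strictly convex boundary. Since $\kappa(\Sigma)=2$, Theorem 1.3 would give $2\le1$. The case of $\mathrm{Ric}>0$ and convex boundary reduces to this one by Note 2.2. ∎

*Proof of Corollary 1.2.* By Proposition 3.1, the reflection of the double of $W_j$ is a smooth involution of $S^4$ that preserves a metric of positive scalar curvature. The fixed sets $\partial W_j$ are pairwise distinct, so these involutions are pairwise nonconjugate.

If one of them preserved a metric of positive Ricci curvature, its fixed set would be totally geodesic. Then $W_j$ would have positive Ricci curvature and convex boundary, contradicting Theorem 1.1. ∎

**Example 6.1.** The obstruction depends only on the boundary and on the intersection form. Let $Y_r$ be the connected sum of $r$ copies of $\Sigma(2,5,7)$. Suppose that $Y_r$ bounds a manifold $W$ with $b^-(W)=0$, $\mathrm{Ric}_\varphi\ge0$ and strictly convex boundary. Attaching $r-1$ 3-handles and applying Theorem 1.3 gives
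$$b^+(W)\ge r-1,$$
even though $Y_r$ bounds a contractible manifold.

In particular, for $r\ge2$, the manifold $Y_r$ is not an embedded totally geodesic hypersurface of any rational homology 4-sphere with positive Ricci curvature. Indeed, both sides of such a hypersurface would be rational homology balls with convex boundary.

For the single Mazur manifold $M$, the inequality of Theorem 1.3 is an equality, so our method says nothing about it.

**Question 6.2.** Is every compact contractible 4-manifold with nonnegative Ricci curvature and strictly convex boundary homeomorphic to $B^4$?
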